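# Chow forms of semistable modules and Uhlenbeck spaces in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Langer proved a valuative separatedness theorem for modules over a Lie algebroid that are semistable for a truncated Hilbert polynomial. We construct quasi-projective moduli spaces of pure modules of this kind, in any characteristic, and determine their points exactly. We deduce that the gauge-theoretic compactification of the moduli space of Hermitian–Yang–Mills connections on a projective manifold is projective. This answers a question of Greb, Sibley, Toma and Wentworth. We also classify Langer's strong S-equivalence classes of slope semistable sheaves.

## 1. Introduction

### 1.1. Setting

Let $S$ be a noetherian affine scheme and $X\subset\mathbb P^N_S$ a closed subscheme. Let $L$ be a Lie algebroid on $X/S$. We assume that $L$ and all $L$-modules are $\mathcal O_X$-coherent. The case $L=0$ gives coherent sheaves. Other examples are Higgs sheaves and integrable connections.

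For a sheaf $F$ of dimension $d$, write its Hilbert polynomial as
$$P_F(m)=r(F)\frac{m^d}{d!}+\alpha_1(F)\frac{m^{d-1}}{(d-1)!}+\alpha_2(F)\frac{m^{d-2}}{(d-2)!}+\cdots,$$
and put $p_F=P_F/r(F)$ and $\mu(F)=\alpha_1(F)/r(F)$.

Fix $0\le e<d$. Write $p\le_e q$ if $p(m)\le q(m)$ for $m\gg0$ after the terms of degree $<e$ are discarded. A module $E$ over an algebraically closed field is **$e$-semistable** if it is pure of dimension $d$ and $p_G\le_e p_E$ for all submodules $G\neq0$. It is **$e$-stable** if moreover the inequality is strict whenever $r(G)<r(E)$. For pure modules this is semistability in Langer's category $\mathrm{Coh}^L_{d,e}$. The case $e=0$ is Gieseker semistability, and $e=d-1$ is slope semistability.

An $e$-semistable $E$ has a Jordan–Hölder filtration, with $e$-stable factors $E_i$ satisfying $p_{E_i}=_e p_E$. Put $\operatorname{gr}E=\bigoplus E_i$. A pure module $F$ has an **$e$-hull** $F^\sharp$, the largest pure module containing $F$ with $\dim F^\sharp/F<e$. Define
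$$\operatorname{gr}^\sharp E=(\operatorname{gr}E)^\sharp,\qquad C(E)=\text{the $(e-1)$-dimensional cycle of the sheaf }\operatorname{gr}^\sharp E/\operatorname{gr}E .$$
We write $E\sim E'$ if $\operatorname{gr}^\sharp E\cong\operatorname{gr}^\sharp E'$ as modules and $C(E)=C(E')$. These invariants do not depend on the filtration, as the proof of Theorem 5.1 will show. For slope semistable torsion-free sheaves on a smooth variety, they are the double dual of $\operatorname{gr}E$ and the usual codimension two cycle.

### 1.2. Previous results

For $e=0$, quasi-projective moduli spaces are due to Gieseker, Maruyama, Simpson [Si] and Langer [L1, L2].

For general $e$, Langer [L2, Theorem 3.2] proved that two semistable limits of one family over a discrete valuation ring are *strongly S-equivalent* (see §8). For $e>0$ he does not construct a moduli space. The known constructions for $e>0$ that are closest to ours have $L=0$ and $X$ smooth over $\mathbb C$:

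* Le Potier [LP], Li [Li] and Huybrechts–Lehn [HL, Ch. 8] treat surfaces. Pavel [P2] treats torsion-free sheaves with $e=1$ in any dimension. In these cases the points are described completely.
* Greb–Toma [GT] treat slope semistable torsion-free sheaves in any dimension, and Pavel [P1] treats slope semistable pure sheaves. For $d\ge3$ they use only weakly normal parameter spaces, and the points are described only in part.
* Greb, Sibley, Toma and Wentworth [GSTW] compactify the moduli space of Hermitian–Yang–Mills connections by a space $\overline M_{\rm HYM}$ whose points are pairs $(\operatorname{gr}^\sharp E,C(E))$. They prove that it is an algebraic space. They ask whether it is a scheme, or even projective [GSTW, §1.6].

### 1.3. New results

Let $\mathcal M$ be the stack of flat families of $e$-semistable $L$-modules on $X/S$ with Hilbert polynomial $P$.

**Theorem A.** *There are a quasi-projective $S$-scheme $M$ and a surjective, universally closed morphism $\Theta:\mathcal M\to M$ such that, over every geometric point of $S$,*
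$$\Theta(E)=\Theta(E')\iff E\sim E'.$$
*If $L=0$, then $M$ is projective over $S$.*

The new range is $e>0$. There is no assumption on the characteristic, the singularities of $X$, or the parameter schemes. These properties determine $M$ up to universal homeomorphism: given two such spaces, the image of $\mathcal M$ in their product maps to both by universal homeomorphisms. As already happens for surfaces, $M$ need not corepresent $\mathcal M$.

**Theorem B.** *The compactification $\overline M_{\rm HYM}$ of [GSTW] is projective, in every dimension.*

Theorem A uses $\sim$ rather than strong S-equivalence. The next theorem compares the two relations and shows that a change of relation is unavoidable.

**Theorem C.** *Let $X$ be a smooth projective variety of dimension $d\geq 2$ over an algebraically closed field, with $L=0$ and $e=d-1$. Let $\mathsf K$ be the Grothendieck group of the category of sheaves on $X$ of dimension $\le d-2$. Put $\kappa(E)=[\operatorname{gr}^\sharp E/\operatorname{gr}E]\in \mathsf K$.*

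1. *Two slope semistable torsion-free sheaves $E,E'$ are strongly S-equivalent if and only if $\operatorname{gr}^\sharp E\cong\operatorname{gr}^\sharp E'$ and $\kappa(E)=\kappa(E')$.*
2. *Suppose $\deg:CH_i(X)\to\mathbb Z$ is injective for all $i\le d-3$, as for $\mathbb P^d$ or a rationally connected threefold. Then the closed points of $M$ are exactly the strong S-equivalence classes in $\mathcal M$.*
3. *There are a complex threefold $X$ and a polynomial $P$ for which no morphism from $\mathcal M$ to a $\mathbb C$-scheme has the strong S-equivalence classes as its fibres.*

### 1.4. Method

We attach to $E$ a single polynomial $\Theta_E$, its *Chow form*. It is a theta function of $E/(f_1^2,\dots,f_e^2)E$, in which the coefficients of the forms $f_i$ are kept as variables. The squares allow differential operators to survive restriction. The divisor of $\Theta_E$ is the sum of a divisor depending only on $\operatorname{gr}^\sharp E$ and a Chow divisor of $C(E)$.

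Several ingredients are borrowed. Restricting determinantal sections goes back to [LP, Li]. Theta functions of Kronecker modules are used as in Álvarez-Cónsul–King [ACK]. Determinantal Chow forms go back to Cayley and to Knudsen–Mumford [KM]. Applying Bogomolov's inequality to an elementary modification is the idea behind the restriction theorems of Bogomolov and Langer [L1].

## 2. Preliminaries

Unless stated otherwise, sheaves live on $\mathbb P^N$ over algebraically closed fields of any characteristic. Boundedness is understood over $\mathbb Z$. We use three standard facts.

**(F1)** ([Gr], [HL, §1.7].) Boundedness is preserved by taking kernels, images, cokernels, $\mathcal Ext$ sheaves, torsion subsheaves and closures of associated points. In a bounded family of pure sheaves, the saturated subsheaves with slope bounded below form a bounded family. Integral curves of bounded degree form a bounded family.

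**(F2)** ([HL, §1.1].) A pure sheaf $F$ of dimension $d$ embeds in its $S_2$-hull $F^{DD}$, with cokernel of dimension $\le d-2$. Every pure extension of $F$ with such a cokernel embeds in $F^{DD}$.

Thus $F^\sharp\subset F^{DD}$ exists. It equals $j_*j^*F$, where $j$ is the inclusion of the complement of $\operatorname{Supp}(F^\sharp/F)$. If a form $h$ of degree $b$ is a non-zero-divisor on $F$, then $F^{DD}/hF^{DD}$ is pure. By the snake lemma, the largest subsheaf of $F/hF$ of dimension $<d-1$ is
$$\ker\big(h:(F^{DD}/F)(-b)\to F^{DD}/F\big).\tag{1}$$
In particular, $F/hF$ is pure for general $h$.

**(F3)** ([L1, Theorem 4.4].) Pure sheaves with fixed Hilbert polynomial and $\mu_{\max}$ bounded above form a bounded family. So do pure $S_2$ sheaves with fixed $d,r,\alpha_1$, with $\mu_{\max}$ bounded above and $\alpha_2$ bounded below.

**Lemma 2.1.** *Given $r$ and $d\ge2$, there is a constant $\beta$ such that every slope semistable pure sheaf $F$ of dimension $d$ with $r(F)\le r$ satisfies $\alpha_2(F)\le\frac12r(F)\mu(F)^2+\beta$.*

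*Proof.* The number $\alpha_2(F)-\frac12r(F)\mu(F)^2$ is unchanged by twisting, and it does not decrease on passing to $F^{DD}$. So we may assume that $F$ is $S_2$ and $0\le\mu(F)<1$. By (F3), such sheaves with $\alpha_2\ge0$ have only finitely many Hilbert polynomials. ∎

### Operator sheaves

Put $E_*=\bigoplus_{n\in\mathbb Z}E(n)$, a sheaf of graded $\mathcal O_*$-modules. An **operator** of degree $c$ is an endomorphism $D$ of $E_*$ that is linear over the base, raises degrees by $c$, and has order $\le1$. The last condition means that $[D,g]$ is $\mathcal O_*$-linear for every local section $g$ of $\mathcal O_*$.

An **operator sheaf** of type $(c_1,\dots,c_s)$, with all $c_i\ge1$, is a coherent sheaf with operators $D_1,\dots,D_s$ of these degrees. No relations are imposed. A subobject is a subsheaf $G$ such that $G_*$ is stable under all $D_i$.

Operators are local, so they preserve saturations of subobjects and extend to hulls. Harder–Narasimhan filtrations exist as usual, and all the definitions of §1.1 apply.

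Let $x_0,\dots,x_N$ be the coordinates. We call the $D_i$ and the $\mathcal O$-linear maps $[D_i,x_j]$ the **basic operators**. Since $g\mapsto[D,g]$ is a derivation, we have:

**(O)** If a subsheaf $G\subset E$ is stable under all $[D,x_j]$, then $D$ induces an $\mathcal O$-linear map $\sigma_D:G\to(E/G)(\deg D)$. This map vanishes if and only if $G$ is stable under $D$.

To show that $G$ is a subobject, we apply (O) first to the $[D_i,x_j]$ and then to the $D_i$.

**Lemma 2.2.** *The $e$-semistable operator sheaves of fixed type and Hilbert polynomial form an algebraic stack $\mathcal N$ of finite type over $\mathbb Z$.*

*Proof.* An operator of degree $c$ is an $\mathcal O$-linear map to $E(c)$ from the degree zero part of the first principal parts of $E_*$. So flat families of operator sheaves form a stack that is affine and of finite type over the stack of coherent sheaves.

Semistability is open by the usual Quot scheme argument [HL, Proposition 2.3.1], because being a subobject is a closed condition by (O).

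Let $c$ bound the degrees of the basic operators, and let $E$ be semistable. Suppose two consecutive Harder–Narasimhan slopes of the underlying sheaf differ by more than $c$. By (O), the corresponding step of the filtration is a destabilizing subobject, which is impossible. So $\mu_{\max}(E)\le\mu(E)+c\,r(E)$, and (F3) gives boundedness. ∎

## 3. Restriction to a double hypersurface

Let $f$ be a form of degree $a$. Since $D(f^2s)=f^2Ds+2f[D,f]s$, the operator $fD$ preserves $f^2E_*$. Hence
$$E_f:=(E/f^2E;\ fD_1,\dots,fD_s)$$
is an operator sheaf of type $(c_i+a)_i$.

**Proposition 3.1.** *Let $1\le e<d$. Fix a type and a bounded family $\mathcal B$ of pure sheaves of dimension $d$. For $a\gg0$ there is, over each algebraically closed field, a dense open set of forms $f$ of degree $a$ that are non-zero-divisors on all members of $\mathcal B$ and have the following property.*

*Let $E$ be an operator sheaf with underlying sheaf in $\mathcal B$ and with $E_f$ pure. Let $0\ne V\subset E_f$ be a saturated subobject with $p_V\ge_{e-1}p_{E_f}$. Then $V$ is the saturation of $G_f$ for a saturated subobject $G\subset E$ with $p_G\ge_ep_E$.*

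*Proof.* Put $b=2a$ and $r=r(E)$. All constants, including those implicit in $O(\cdot)$, depend only on $\mathcal B$ and the type.

Vanishing on an integral curve imposes at least $a+1$ conditions on $f$. So by (F1), for any constant $C_0$ and $a\gg0$, a general $f$ satisfies:

> $(\star)$ The form $f$ vanishes on no subvariety of positive dimension and degree $\le C_0$.

We take $C_0$ larger than the finitely many constants to which $(\star)$ is applied below. None of them depends on $a$ or $C_0$. In particular $C_0\ge r$, so $f$ is a non-zero-divisor on $E$.

*Step 1: the slopes of the preimage of $V$.* Let $\widetilde V\subset E$ be this preimage, so that $E(-b)\cong f^2E\subset\widetilde V\subset E$. Let $\mu_1\ge\dots\ge\mu_r$ be the Harder–Narasimhan slopes of the sheaf $\widetilde V$, repeated according to multiplicity. The two inclusions give $-b-O(1)\le\mu_i\le O(1)$.

From $P_V(m)=P_{\widetilde V}(m)-P_E(m-b)$ and Lemma 2.1, we get
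$$r(V)=\sum_i(\mu_i+b)+O(1),\qquad r(V)\mu(V)\le\tfrac12\sum_i\mu_i^2-\tfrac12rb^2+O(b).$$
Since $e-1\le d-2$, the hypothesis implies $\mu(V)\ge\mu(E_f)=\mu(E)-b/2$. Also $r(V)\le rb$. Combining these statements gives
$$\sum_i\mu_i(\mu_i+b)\ge-O(b).$$
Every summand is at most $O(b)$, so every summand is at least $-O(b)$. Hence there is a constant $C_1$ such that each $\mu_i$ lies within $C_1$ of either $0$ or $-b$.

*Step 2: construction of $G$.* Assume $b>2C_1$. Let $G'\subset\widetilde V$ be the step of the filtration with slopes $\ge-C_1$, and let $\rho$ be its multiplicity. Then $r(V)=\rho b+O(1)$.

Let $G$ be the saturation of $G'$ in $E$, and put $Q=E/G$. By (F1), $G$ and $Q$ lie in bounded families independent of $a$.

The multiplicity of $G/G'$ in dimension $d-1$ is $O(1)$. By $(\star)$, we have $G=G'$ at every $(d-1)$-dimensional point of $\{f=0\}$. As $V$ is saturated, it contains the subsheaf $G/f^2G$ of $E/f^2E$.

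The quotient $T=V/(G/f^2G)$ is supported on $\{f=0\}$. Its multiplicity in dimension $d-1$ is $r(V)-\rho b=O(1)$. By $(\star)$ again, $\dim T\le d-2$. Thus $V$ is the saturation of $G/f^2G$, and $\rho>0$.

*Step 3: $G$ is a subobject.* Let $D$ be a basic operator for which $\sigma_D$ is defined. The subsheaf $\widetilde V$ is stable under $fD$, and it agrees with $G+f^2E$ outside a set of dimension $\le d-2$. Outside that set we therefore have $f\sigma_D(G_*)\subset f^2Q_*$, and so $\sigma_D(G_*)\subset fQ_*$.

If $\sigma_D\ne0$, the slope of its image gives
$$\mu_{\min}(G)\le\mu_{\max}(Q)+\deg D-a.$$
This is impossible for $a\gg0$. By (O), $G$ is a subobject.

*Step 4: the Hilbert polynomial of $G$.* The sheaf $T$ is the torsion subsheaf of $Q/f^2Q$. By (1), it embeds in a twist of $Q^{DD}/Q$. Its associated points lie on $\{f=0\}$, so (F1) and $(\star)$ show that $T$ has finite length $O(1)$.

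Put $\Delta=P_G-\rho\, p_E$. This polynomial ranges over a finite set, and
$$P_V(m)-r(V)p_{E_f}(m)=\Delta(m)-\Delta(m-b)+\operatorname{length}T.$$
Suppose $\Delta<_e0$, with leading term $-\gamma m^j$, where $\gamma>0$ and $j\ge e$. If $j\ge2$, the right side has leading term $-j\gamma b\,m^{j-1}$. If $j=1$, it equals $-\gamma b+O(1)$, which is negative for $a\gg0$. Both cases contradict $p_V\ge_{e-1}p_{E_f}$. ∎

**Corollary 3.2.** *Choose $f$ as in Proposition 3.1 for the members of $\mathcal B$ and their pairwise direct sums. Let $E,E'$ be $e$-stable operator sheaves with underlying sheaves in $\mathcal B$. Assume that $p_E=_ep_{E'}$ and that $E_f,E'_f$ are pure.*

1. *The operator sheaf $E_f$ is $(e-1)$-stable.*
2. *If $E_f$ and $E'_f$ have isomorphic $(e-1)$-hulls, then $E$ and $E'$ have isomorphic $e$-hulls.*

*Proof.* Part (1) is immediate from the proposition.

For (2), intersect the graph of the isomorphism with $E_f\oplus E'_f$. This gives a saturated subobject $V$ with $p_V=_{e-1}p_{E_f\oplus E'_f}$. The proposition yields $G\subset E\oplus E'$ with $p_G\ge_ep_E$ and $r(G)=r(E)=r(E')$. Both projections of $G$ are nonzero.

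Since $E\oplus E'$ is $e$-semistable, the image $I$ of $G\to E$ satisfies $p_I\ge_ep_E$. Stability gives $\dim E/I<e$. Comparing multiplicities shows that $G\to E$ is injective. So $G^\sharp\cong E^\sharp$, and likewise $G^\sharp\cong E'^\sharp$. ∎

## 4. Kronecker modules

Fix a type and integers $m>n$. Let $W$ be the finite set of words of total degree $m-n$ in the letters $x_j,D_i$.

A **Kronecker module** $\Lambda$ is a pair of finite-dimensional vector spaces with maps $\Lambda_w:\Lambda_0\to\Lambda_1$ for $w\in W$. It is semistable if
$$\dim U_1\cdot\dim\Lambda_0\ge\dim U_0\cdot\dim\Lambda_1$$
for all submodules $(U_0,U_1)$. It is stable if this is strict for proper nonzero submodules.

An operator sheaf $F$ gives the Kronecker module $\Gamma(F)=\big(H^0(F(n)),H^0(F(m))\big)$. The next lemma adapts an argument of [ACK].

**Lemma 4.1.** *Consider $0$-stable operator sheaves of fixed type whose underlying sheaves are bounded. Assume they have the same reduced Hilbert polynomial $p$, of degree $d'\ge1$. For $n\gg0$ and then $m\gg n$, each $\Gamma(F)$ is stable and determines $F$ up to isomorphism among these operator sheaves.*

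*Proof.* Let $F$ be one of these operator sheaves or a sum of two. Let $r$ bound $r(F)$.

*Claim 1. For $n\gg0$, every nonzero saturated subobject $G\subset F$ satisfies $h^0(G(n))\le r(G)p(n)$. If equality holds, then $p_G=p$ and $G$ is $n$-regular.*

Choose a finite linear projection $\pi$ from the support of $F$ to $\mathbb P^{d'}$. The sheaves $\pi_*F$ are torsion-free. They are bounded, since their twists have the same cohomology as those of $F$. So $\pi_*F\subset\mathcal O(c_0)^{r(F)}$ for a constant $c_0$.

Put $\rho=r(G)$. Then $\pi_*G$ has a filtration by $\rho$ torsion-free rank one factors of degrees $g_i\le c_0$.

Choose $C$ so large that
$$(\rho-1)\binom{n+c_0+d'}{d'}+\binom{n-C+d'}{d'}<\rho\,p(n)$$
for all $1\le\rho\le r$ and $n\gg0$. This is possible by comparing coefficients of $n^{d'-1}$. If some $g_i\le-C$, the claim holds with strict inequality. The remaining $G$ are bounded by (F1). For them, the claim follows from $p_G\le p$.

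*Claim 2. For $m\gg n$, every subspace $0\ne U\subset H^0(F(n))$ satisfies*
$$\frac{\dim WU}{p(m)}\ge\frac{\dim U}{p(n)},$$
*where $WU=\sum_w wU$. If equality holds, then $U=H^0(G(n))$ for an $n$-regular saturated subobject $G$ with $p_G=p$.*

Let $G_l\subset F$ be the subsheaf generated by the images of $U$ under words of length $\le l$ in the basic operators. Basic operators map $G_{l*}$ into $G_{l+1,*}$. For some $l<r$ we have $r(G_l)=r(G_{l+1})$. Then the saturation $G$ of $G_l$ is a subobject, and it is also the saturation of $G_r$.

For fixed $n$, the sheaves $G_r$ and the kernels of the surjections defining them are bounded. So for $m\gg n$ we have $H^0(G_r(m))\subset WU$ and $h^0(G_r(m))=P_{G_r}(m)$.

Only finitely many polynomials $P_{G_r}$ occur, and $P_{G_r}(m)/p(m)\to r(G)$. This gives strict inequality when $\dim U<r(G)p(n)$. Otherwise Claim 1 shows that $U=H^0(G(n))$, that $p_G=p$, and that $WU=H^0(G(m))$. This proves Claim 2.

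For stable $F$, Claim 2 says that $\Gamma(F)$ is stable. Given an isomorphism $\Gamma(F)\cong\Gamma(F')$, apply Claim 2 to its graph in $\Gamma(F\oplus F')$. We obtain $G\subset F\oplus F'$ such that $H^0(G(n))$ maps isomorphically to both $H^0(F(n))$ and $H^0(F'(n))$. The projections of $G$ are then surjections between pure sheaves of equal multiplicity. Hence they are isomorphisms. ∎

Fix positive dimensions $v_i=\dim\Lambda_i$. For $t\ge1$, put $(u_0,u_1)=(tv_1,tv_0)$. For a tuple $\delta=(\delta_w)$ of $u_1\times u_0$ matrices, define
$$\theta^t_\Lambda(\delta)=\det\Big(\sum_w\delta_w\otimes\Lambda_w:\Lambda_0^{u_0}\to\Lambda_1^{u_1}\Big).$$
This polynomial in $\delta$ is well defined up to a nonzero scalar.

**Lemma 4.2.** *There is a $t$, independent of the algebraically closed field, such that $\theta^t_\Lambda\neq0$ for all semistable $\Lambda$, and semistable modules with proportional $\theta^t$ have the same Jordan–Hölder factors.*

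*Proof.* In every characteristic, the functions $\Lambda\mapsto\theta^t_\Lambda(\delta)$ span the degree $t$ part of the ring of semi-invariants for this stability condition [DW, DZ]. By King [Ki], their non-vanishing loci cover exactly the semistable locus, and the Proj of this ring parametrizes S-equivalence classes.

It remains to choose $t$ uniformly. Work on the space of Kronecker modules over $\mathbb Z$, and let $t$ run through the factorials. Using block diagonal $\delta$, we see that the open sets $\{\theta^t\ne0\}$ increase. By noetherianity, they eventually equal the semistable locus.

From then on, block diagonal $\delta$ also show that the closed sets of semistable pairs with proportional $\theta^t$ decrease. They therefore eventually equal their intersection, which is S-equivalence. ∎

## 5. The Chow form

**Theorem 5.1.** *For $\mathcal N$ as in Lemma 2.2, there is a morphism $\mathcal N\to\mathbb P^\nu_{\mathbb Z}$, for some $\nu$, whose geometric fibres are exactly the $\sim$-classes.*

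*Proof.*

**Step 1: choice of constants.** The members of $\mathcal N$ and all their Jordan–Hölder factors form a bounded family $\mathcal B_0$, by (F1).

For $i=1,\dots,e$ in turn, choose $a_i$ so that Corollary 3.2 applies to $\mathcal B_{i-1}$, with $(d-i+1,e-i+1)$ in place of $(d,e)$. Let $\mathcal B_i$ be the bounded family of the resulting pure restrictions.

Let $\mathbb A$ be the affine space of tuples $f=(f_1,\dots,f_e)$ with $\deg f_i=a_i$. Write
$$E_f=E/(f_1^2,\dots,f_e^2)E,\qquad\text{with operators } f_1\cdots f_eD_i .$$
Call $f$ **admissible** for a Jordan–Hölder factor $F$ if each $f_i$ lies in the open set of Corollary 3.2 and all successive restrictions of $F$ are pure. By (1), any finite set of factors has a common admissible $f$.

For admissible $f$, the operator sheaf $F_f$ is $0$-stable of dimension $d-e\ge1$. Its Hilbert polynomial is an $e$-fold difference of $P_F$. So its reduced Hilbert polynomial $p$ is the same for all $F$.

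Choose $m\gg n\gg0$ as in Lemma 4.1 for these $F_f$. We also require that $p(m)>p(n)>0$ and that $\mathcal B_0$ is $(n-2\sum a_i)$-regular.

Choose $(u_0,u_1)$ by Lemma 4.2 for the dimensions of $\Gamma(E_f)$, where $E\in\mathcal N$ and $f$ is admissible for its factors. Then
$$u_0\,p(n)=u_1\,p(m),\qquad u_0>u_1 .$$
Let $\mathbb D$ be the affine space of the tuples $\delta$, and put $Y=\mathbb A\times\mathbb D$.

**Step 2: regularity in codimension one.** *For any pure sheaf $E$ of dimension $d$ over $k$, the sequence $f_1^2,\dots,f_e^2$ is $E$-regular at every point $\xi\in\mathbb A_k$ of codimension $\le1$.*

Transcendence degree is additive. So at $\xi$, the form $f_i$ is generic over the field generated by the coefficients of $f_1,\dots,f_{i-1}$, with at most one exception $i_0$. The exceptional form is a point of codimension one over that field.

Generic forms are non-zero-divisors on any sheaf, and they preserve purity by (1). Hence $E/(f_1^2,\dots,f_{i_0-1}^2)E$ is pure of positive dimension. Geometrically, its zero-divisors form a finite union of linear subspaces of codimension $\ge a_{i_0}+1\ge2$. So $f_{i_0}$ is also a non-zero-divisor, which proves the assertion.

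**Step 3: the Chow form of a family.** Let $\mathcal E$ be a family in $\mathcal N$ over a noetherian scheme $B$. Let $U\subset B\times\mathbb A$ be the locus where $f_1^2,\dots,f_e^2$ is regular on the fibre. It is open. Over $U$, the sheaf $\mathcal E_f$ is flat and is resolved by the Koszul complex [EGA IV, 11.3.7].

Let $q$ denote projection along $\mathbb P^N$, and let $l\in\{n,m\}$. By the choice of $n$, the terms of the Koszul complex twisted by $l$ have no higher cohomology on fibres. So the same holds for $\mathcal E_f(l)$, and $q_*\mathcal E_f(l)$ is locally free. The Koszul resolution identifies its determinant with the pullback of the line bundle
$$\lambda_l=\bigotimes_{I\subset\{1,\dots,e\}}\Big(\det q_*\mathcal E\big(l-2\textstyle\sum_{i\in I}a_i\big)\Big)^{(-1)^{|I|}}$$
on $B$.

On $U\times\mathbb D$ we have a map of vector bundles of equal rank,
$$\varphi_{\mathcal E}=\sum_w\delta_w\otimes w:\ \big(q_*\mathcal E_f(n)\big)^{u_0}\longrightarrow\big(q_*\mathcal E_f(m)\big)^{u_1}.$$
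Its determinant is a section of the pullback of $\lambda=\lambda_m^{u_1}\otimes\lambda_n^{-u_0}$.

By Step 2, the complement of $U\times\mathbb D$ has codimension $\ge2$ in each fibre of the smooth morphism $B\times Y\to B$. So $B\times Y$ has depth $\ge2$ along this complement, and the section extends uniquely. We obtain a polynomial
$$\Theta_{\mathcal E}(f,\delta)\in H^0(B,\lambda)\otimes\mathbb Z[Y].$$
By uniqueness of the extension, it is compatible with isomorphisms and base change. Since $\mathcal N$ is quasi-compact, only finitely many monomials ever occur.

Let $E$ be a geometric fibre with Jordan–Hölder factors $E_i$, and let $f$ be admissible for them. Then $f\in U$. The module $\Gamma(E_f)$ has a filtration with stable factors $\Gamma((E_i)_f)$, whose dimension vectors are proportional. So $\Gamma(E_f)$ is semistable, and
$$\Theta_E(f,\cdot)=\theta^t_{\Gamma(E_f)}\neq0.\tag{2}$$
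Thus the coefficients of $\Theta_{\mathcal E}$ generate $\lambda$, and they define a morphism $\mathcal N\to\mathbb P^\nu_{\mathbb Z}$. Two geometric points $E,E'$ have the same image exactly when $\operatorname{div}\Theta_E=\operatorname{div}\Theta_{E'}$ on $Y_k$.

**Step 4: the divisor of $\Theta_E$.** Work over an algebraically closed field $k$. For a subvariety $Z\subset\mathbb P^N$, put
$$I_Z=\{(z,f,\delta)\in Z\times Y: f_1(z)=\dots=f_e(z)=0\}.$$
This is a vector bundle over $Z$, of total dimension $\dim Y+\dim Z-e$.

Suppose $\dim Z=e-1$. Take $e$ general forms through a point $z\in Z$. They cut $Z$ in a finite set, and they have no common zero on a given $(e-1)$-dimensional variety that misses $z$. Hence $I_Z$ maps generically finitely, with some degree $n_Z\ge1$, onto a prime divisor $\mathrm{Ch}_Z\subset Y$. Moreover, $\mathrm{Ch}_Z$ determines $Z$.

Put $F=\operatorname{gr}E$, $H=F^\sharp$ and $T=H/F$. Write $C(E)=\sum c_ZZ$. We claim that
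$$\operatorname{div}\Theta_E=\mathfrak D(H)+2^e(u_0-u_1)\sum_Zc_Z\,n_Z\,\mathrm{Ch}_Z,\tag{3}$$
where $\mathfrak D(H)$ depends only on the isomorphism class of the operator sheaf $H$.

Let $A$ be the local ring of $Y$ at a point $\eta$ of codimension one, and work on $\mathbb P^N_A$. By Step 2, the restrictions of pure sheaves are $A$-flat, and restriction is exact on the Jordan–Hölder filtration. So $\varphi_E$ is block triangular with diagonal blocks $\varphi_{E_i}$. Thus
$$\operatorname{ord}_\eta\Theta_E=\operatorname{ord}_\eta\det\varphi_F .$$

The map $F_f\to H_f$ is an isomorphism over the fraction field of $A$, since $\dim T<e$. By flatness it is injective. So we have an exact sequence
$$0\to F_f\to H_f\to T_f\to0.$$

By the dimension count above, the support of $T_f$ consists of the generic points of those $I_Z$ with $c_Z>0$ and $\mathrm{Ch}_Z=\overline{\{\eta\}}$. Locally on $\mathbb P^N$, the values of the $f_i$ are part of a system of linear coordinates on the fibres of $\mathbb P^N\times Y\to\mathbb P^N$. So $T_f$ has length $2^ec_Z$ at the generic point of $I_Z$. Therefore $H^0(T_f(l))$ has $A$-length
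$$\ell=\begin{cases}2^ec_Zn_Z&\text{if }\overline{\{\eta\}}=\mathrm{Ch}_Z,\\0&\text{if $\overline{\{\eta\}}$ is not of this form,}\end{cases}$$
independently of $l$.

For $l=n,m$ we have $H^1(F_f(l))=0$. So $H^0(F_f(l))\subset H^0(H_f(l))$ is an inclusion of free $A$-modules of colength $\ell$. These inclusions intertwine $\varphi_F$ with the analogous map $\varphi_H$. Taking determinants gives
$$u_1\ell+\operatorname{ord}_\eta\det\varphi_F=\operatorname{ord}_\eta\det\varphi_H+u_0\ell .$$
This proves (3), with $\mathfrak D(H)=\sum_\eta(\operatorname{ord}_\eta\det\varphi_H)\,\overline{\{\eta\}}$.

**Step 5: the fibres.** If $E\sim E'$, then (3) shows that $\Theta_E$ and $\Theta_{E'}$ are proportional.

Conversely, suppose they are proportional. Choose $f$ admissible for the factors of both. By (2) and Lemma 4.2, the modules $\Gamma((E_i)_f)$ and $\Gamma((E'_i)_f)$ are isomorphic after reordering. Lemma 4.1 gives $(E_i)_f\cong(E'_i)_f$. Applying Corollary 3.2(2) $e$ times gives $E_i^\sharp\cong E_i'^\sharp$.

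Hence $\operatorname{gr}^\sharp E\cong\operatorname{gr}^\sharp E'$. Since $u_0>u_1$, formula (3) now gives $C(E)=C(E')$.

The filtrations were arbitrary. Taking $E'=E$ therefore shows that $\operatorname{gr}^\sharp E$ and $C(E)$ are well defined. ∎

## 6. Proof of Theorem A

To obtain a moduli space, we need a locally closed image. We get one by embedding $\mathcal N$ in a universally closed stack to which Theorem 5.1 still applies.

Let $R$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $K$ and algebraically closed residue field $k$. A **model** of an operator sheaf over $K$ is an $R$-flat operator sheaf with that generic fibre. The following is Langton's argument [Lt], in the form of [HL, §2.B].

**Lemma 6.1.** *If a geometrically $e$-semistable operator sheaf $E$ over $K$ has a model, then it has a model with $e$-semistable special fibre.*

*Proof.* We first reduce to the Gieseker case. Subobjects and quotients of $E$ have models.

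Given $0\to E'\to E\to E''\to0$ and models $F',F''$ of the ends, there is a model of $E$ that is an extension of $F''$ by a copy of $F'$. To see this, rescale any model so that its image contains $F''$. Take the preimage of $F''$, and add $\pi^{-n}F'$ with $n\gg0$.

The Gieseker Harder–Narasimhan factors of $E$ over $K$ have reduced Hilbert polynomials $=_ep_E$. So it suffices to find a model with $0$-semistable special fibre when $E$ is $0$-semistable over $K$.

Suppose there is none. For a sheaf $B$ of dimension $\le d$, put $\Delta(B)=P_B-r(B)p_E$, where now $r(B)=0$ if $\dim B<d$. For each model, $\Delta$ has a positive maximum on the subobjects of the special fibre. Let $\gamma m^j$ be its leading term. Since $j\le d-1$ and $\gamma\in\frac1{d!\,r(E)}\mathbb Z_{>0}$, we can choose a model $F^0$ with $(j,\gamma)$ lexicographically minimal.

Suppose $F^n$ is a model with this leading term. Let $B^n\subset F^n_k$ be maximal among subobjects with $\Delta(B^n)=_j\gamma m^j$, and put $G^n=F^n_k/B^n$. Every nonzero subobject of $G^n$ has $\Delta<_j0$. In particular, $G^n$ is pure.

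Put $F^{n+1}=\ker(F^n\to G^n)$. There is an exact sequence
$$0\to G^n\to F^{n+1}_k\to B^n\to0.$$
So every subobject of $F^{n+1}_k$ has $\Delta\le_j\gamma m^j$, with equality only if it meets $G^n$ trivially. By minimality, $F^{n+1}$ has the same leading term. Thus the construction continues, and $\pi$ induces injections $G^n\hookrightarrow G^{n+1}$.

Eventually $r(G^n)$ is constant, and then the cokernels have dimension $<j\le d-1$. By (F2), the chain stabilizes. Renumber so that all these maps are isomorphisms.

Then $F^i=\pi^iF^0+F^n$ for $i\le n$. So the sheaves $F^0/F^n$ are flat over $R/\pi^n$ and form a compatible system with special fibre $G^0$. By Grothendieck's existence theorem, they come from an $R$-flat quotient of $F^0$. Its kernel $\bigcap F^n$ is a subobject. Since $\Delta(G^0)<0$, this destabilizes $E$, a contradiction. ∎

**Proposition 6.2.** *There are an open subscheme $\Omega$ of a projective space over $\mathbb Z$ and a universally closed morphism $\mathcal N\to\Omega$ whose geometric fibres are the $\sim$-classes.*

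*Proof.* A **pair** consists of sheaves $E_1,E_0$, an $\mathcal O$-linear map $D_0:E_1\to E_0$, and operators $D_i:E_{1*}\to E_{0*}$ of order $\le1$ and degree $c_i$, for $1\le i\le s$.

Fix $\tau\geq1$. Regard a pair as the operator sheaf $E_1\oplus E_0(-\tau)$, with operators
$$(y,y')\mapsto(0,D_iy)\quad(0\le i\le s),\qquad(y,y')\mapsto(x_jy,0)\quad(0\le j\le N).$$
Its subobjects are exactly the subpairs.

An operator sheaf $E$ gives a pair $\widetilde E$ with $E_1=E_0=E$ and $D_0=\mathrm{id}$. This functor is exact and fully faithful, and it commutes with hulls.

Let $E$ be a Jordan–Hölder factor of a member of $\mathcal N$. We claim that $\widetilde E$ is $e$-stable for $\tau\gg0$, uniformly in $E$. A saturated subobject has the form $G_1\oplus G_0(-\tau)$ with $G_1\subset G_0$.

If $r(G_1)<r(G_0)$, its slope is at most
$$\mu_{\max}(E)-\frac\tau2-\frac{\tau}{4r(E)}.$$
For $\tau\gg0$ this is less than $\mu(\widetilde E)=\mu(E)-\tau/2$.

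Otherwise $G_1=G_0=G$ is a subobject of $E$. Then $p_{\widetilde G}-p_{\widetilde E}$ has the same leading term as $p_G-p_E$. This proves the claim.

Fix such a $\tau$. The functor takes Jordan–Hölder filtrations to Jordan–Hölder filtrations, and it doubles cycles. So $E\sim E'$ if and only if $\widetilde E\sim\widetilde E'$.

Let $\overline{\mathcal N}$ be the stack of $e$-semistable pairs with $P_{E_1}=P_{E_0}=P$. It is of finite type, as in Lemma 2.2. The comparison of leading terms also shows that $E$ is semistable whenever $\widetilde E$ is. So $\mathcal N$ is the open substack on which $D_0$ is an isomorphism.

Every pair over $K$ has a model. Indeed, choose a coherent lattice in $E_1$. Its images under the $D_i$ generate a coherent sheaf, because the $D_i$ have order $\le1$. Choose a lattice in $E_0$ containing this sheaf. By Lemma 6.1 and the valuative criterion, $\overline{\mathcal N}$ is universally closed over $\mathbb Z$.

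Theorem 5.1, applied to the new type, therefore gives a universally closed morphism $\overline\Theta:\overline{\mathcal N}\to\mathbb P^\nu_{\mathbb Z}$ whose fibres are the $\sim$-classes.

Suppose a pair in $\overline{\mathcal N}$ is equivalent to some $\widetilde E$. Then $D_0$ is injective on its Jordan–Hölder factors, and hence on $E_1$. Since $P_{E_1}=P_{E_0}$, it is an isomorphism. So $\mathcal N$ is a union of fibres of $\overline\Theta$.

Let $\Omega$ be the complement of the closed set $\overline\Theta(\overline{\mathcal N}\setminus\mathcal N)$. Then $\overline\Theta^{-1}(\Omega)=\mathcal N$, which proves the proposition. ∎

*Proof of Theorem A.* Choose $c\ge0$ and finitely many sections $\ell_i$ generating $L(c)$. Let $\alpha$ be the anchor of $L$.

For a local section $g$ of $\mathcal O(n)$, the form $x_j\,dg-ng\,dx_j$ is a section of $\Omega_{\mathbb P^N}(n+1)$. For an $L$-module $E$ and a local section $y$ of $E$, define
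$$D_{ij}(g\otimes y)=x_jg\,\ell_i(y)+\big\langle\alpha(\ell_i),\,x_j\,dg-ng\,dx_j\big\rangle\,y .$$
By the Leibniz rule, this is a well-defined operator of degree $c+1$. In degree zero it equals $x_j\ell_i$.

So the subobjects of $(E;D_{ij})$ are exactly the $L$-submodules, and morphisms between such operator sheaves are exactly the $L$-linear maps. The construction therefore preserves and reflects semistability and $\sim$. The stack $\mathcal M$ is of finite type by the argument of Lemma 2.2, and we obtain a morphism $\mathcal M\to\mathcal N_S$.

This morphism satisfies the valuative criterion for universal closedness. Indeed, let $F$ be a model whose generic fibre comes from an $L$-module. Since $F\subset F_K$, the ideal of $X$ annihilates $F$. Also $F$ is stable under all $x_j\ell_i$, and hence under $L$.

Thus $\mathcal M\to\Omega_S$ is universally closed. Its scheme-theoretic image $M$ has the required properties.

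If $L=0$, every sheaf over $K$ has a model. By Lemma 6.1, $\mathcal M\to S$ is universally closed. So $M$ is proper over $S$, and hence projective. ∎

## 7. Proof of Theorem B

Let $X$ be a polarized complex projective manifold, and fix the rank, Chern classes and determinant. Let $\mathcal R$ be the weak normalization of the locus in the Quot scheme used in [GT] to parametrize the slope semistable sheaves with these invariants. We use the following results.

* By [GT, Main Theorem and §5], there are a weakly normal projective variety $M^{\mu ss}$ and a surjective classifying morphism $q:\mathcal R\to M^{\mu ss}$. It is constant on isomorphism classes, and $q(E)=q(E')$ implies $E\sim E'$.
* Let $\overline M^\mu\subset M^{\mu ss}$ be the closure of the locus of stable bundles. By [GSTW, Theorem 1.2 and §§1.4–1.5], there is a finite surjection $\overline\Phi:\overline M^\mu\to\overline M_{\rm HYM}$ sending $q(E)$ to $(\operatorname{gr}^\sharp E,C(E))$. The complex space $\overline M_{\rm HYM}$ is the quotient, in Cartan's sense, of $\overline M^\mu$ by the fibres of $\overline\Phi$. Thus a function on it is holomorphic when its pullback is.

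Apply Theorem A with $L=0$ and $e=\dim X-1$. Let $Z$ be the image of $(q,\Theta):\mathcal R\to M^{\mu ss}\times M$. It is closed by Langton's theorem, since the fixed invariants are preserved under specialization. Give it the reduced structure.

Because $q(E)=q(E')$ implies $\Theta(E)=\Theta(E')$, the projection $Z\to M^{\mu ss}$ is proper and bijective. By weak normality it is an isomorphism. So $\Theta$ factors through a morphism $M^{\mu ss}\to M$.

By Theorem A, the restriction of this morphism to $\overline M^\mu$ has exactly the same fibres as $\overline\Phi$. It therefore descends to an injective holomorphic map
$$\overline M_{\rm HYM}\to M.$$
The source is compact, so this map is finite. A complex space that is finite over a projective scheme is projective. ∎

## 8. Proof of Theorem C

Call a sheaf **small** if it has dimension $\le d-2$. Fix a slope. Let $\mathcal A$ be the abelian category of sheaves with small torsion whose torsion-free quotient is zero or slope semistable of that slope.

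Following [L2, Definition 2.4], two objects are **strongly S-equivalent** if they have filtrations in $\mathcal A$ with isomorphic factors, up to order. By Schreier's refinement theorem, this is an equivalence relation.

The classes $\langle E\rangle$ form a commutative monoid under direct sum, and $\langle\cdot\rangle$ is additive on exact sequences in $\mathcal A$. The group $\mathsf K$ is the group completion of the submonoid of small sheaves.

**(1), necessity.** Call $F\in\mathcal A$ *elementary* if it is small or slope stable modulo torsion. For such $F$, put
$$\kappa(F)=[\operatorname{coker}(F\to F^{\vee\vee})]-[\ker(F\to F^{\vee\vee})].$$
Consider a short exact sequence in $\mathcal A$ with elementary middle term. One end is small and the other is elementary. So the double duals form an exact sequence, and $\kappa$ is additive by the snake lemma.

Now take any filtration of $E$ with elementary factors $F_i$. By Schreier's theorem, $\bigoplus F_i^{\vee\vee}$ and $\sum\kappa(F_i)$ depend only on $\langle E\rangle$. For torsion-free $E$ they are $\operatorname{gr}^\sharp E$ and $\kappa(E)$.

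**(1), sufficiency.** We first prove an absorption property:

> If $G\in\mathcal A$ has positive rank and $T$ is small, then $\langle G\rangle=\langle G'\rangle+\langle T\rangle$ for some $G'\in\mathcal A$.

Assume $T\neq0$, and let $Z$ be a top-dimensional component of its support, with the reduced structure. For $n\gg0$, the sheaf $\mathcal O_Z(-n)$ embeds in both $T$ and $G|_Z$. Hence
$$\langle G\rangle=\langle G_1\rangle+\langle\mathcal O_Z(-n)\rangle,\qquad\langle T\rangle=\langle T_1\rangle+\langle\mathcal O_Z(-n)\rangle .$$
Here $G_1$ has positive rank, and $T_1$ has lexicographically smaller dimension and multiplicity than $T$. The property follows by induction.

Now suppose the invariants of $E$ and $E'$ agree. View $\operatorname{gr}E$ and $\operatorname{gr}E'$ inside their common hull, and let $G$ be their intersection. The small sheaves $A=\operatorname{gr}E/G$ and $A'=\operatorname{gr}E'/G$ have the same class in $\mathsf K$. So $\langle A\rangle+\langle T\rangle=\langle A'\rangle+\langle T\rangle$ for some small $T$. By absorption,
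$$\langle E\rangle=\langle G'\rangle+\langle T\rangle+\langle A\rangle=\langle G'\rangle+\langle T\rangle+\langle A'\rangle=\langle E'\rangle .$$

**(2).** Let $\mathsf K_i\subset\mathsf K$ be generated by the sheaves of dimension $\le i$. For $i\le d-3$, the map $Z\mapsto[\mathcal O_Z]$ induces a surjection
$$CH_i(X)\to\mathsf K_i/\mathsf K_{i-1}.\tag{4}$$
Indeed, the usual proof [Fu, Example 15.1.5] involves only sheaves on $(i+1)$-dimensional subvarieties, and these are small.

Suppose $E\sim E'$ and $P_E=P_{E'}$. Then $\kappa(E)-\kappa(E')$ lies in $\mathsf K_{d-3}$ and has Hilbert polynomial zero. By (4) and injectivity of the degree, an element of $\mathsf K_i$ with Hilbert polynomial zero lies in $\mathsf K_{i-1}$. Descending induction gives $\kappa(E)=\kappa(E')$.

Conversely, $\kappa(E)$ determines $C(E)$. So the assertion follows from (1) and Theorem A.

**(3).** Let $X=X_0\times\mathbb P^1$, where $X_0$ is a complex elliptic K3 surface with infinitely many sections. Consider the flat family of ideal sheaves $I_x$, for $x\in X$. We have $\operatorname{gr}^\sharp I_x=\mathcal O_X$ and $\kappa(I_x)=[\mathcal O_x]$.

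The sections are rational curves. Each meets a fixed singular fibre, which is a connected union of rational curves. So the points of $X$ lying over the sections are all rationally equivalent, and they are Zariski dense. By (4) and (1), their ideal sheaves are strongly S-equivalent.

A morphism from $\mathcal M$ to a scheme that is constant on strong S-equivalence classes therefore sends all the $I_x$ to one point.

On the other hand, Mumford's theorem [Mu] gives points $x,y$ with different classes in $CH_0(X)_{\mathbb Q}$. Applying the Chern character shows that $[\mathcal O_x]\ne[\mathcal O_y]$ in $\mathsf K$. So $I_x$ and $I_y$ are not strongly S-equivalent. ∎

*Remark.* Theorem C corrects [L2, Example 2.13], which asserts that $I_x$ and $I_y$ are never strongly S-equivalent for $x\ne y$ when $d\ge3$. On $\mathbb P^3$, both are extensions of $\mathcal O_\ell(-1)$ by $I_\ell$, where $\ell$ is the line through $x$ and $y$. The cancellation statement [L2, Lemma 2.9(3)] fails for the same reason. It is not used here.
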